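\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\bu}{\mathbf u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title[Whitehead's Problem]{Whitehead's Problem in Hyperbolic Groups and Amalgams of Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whitehead's problem for a group asks whether some automorphism carries one given tuple of elements to another. Dahmani and Guirardel showed that it is decidable in hyperbolic groups. We prove that it is decidable in polynomial time in every virtually torsion-free hyperbolic group and in every one-ended hyperbolic group. This includes amalgams of finite groups and closed hyperbolic surface groups.

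For one-ended groups we show that an automorphism of polynomial size exists whenever any automorphism does. For groups with infinitely many ends we use minimal cuts to attach a splitting to the input, and pass to its vertex groups.
\end{abstract}
\maketitle

\section{Introduction}

Our goal is a polynomial time algorithm for the automorphic orbit problem in hyperbolic groups.

Stallings \cite{St} answered questions about subgroups of a free group by folding labelled graphs. Markus-Epstein \cite{ME} extended his method to amalgams of finite groups, kept its polynomial running time, and set the aim of carrying such algorithms to further classes of groups. For subgroup problems this programme cannot reach all hyperbolic groups, since their membership problem may be undecidable \cite{Ri}. We show that there is no such barrier for another classical problem about labelled graphs, in which the labels may be changed by an automorphism.

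A \emph{system} in a group $G$ is a list $\bu=(u^1,\dots,u^k)$ of finite tuples of elements. We write $\bu\sim\bu'$ if each $u^j$ is simultaneously conjugate to $u'^j$. \emph{Whitehead's problem} $\Wh(G,k)$ asks, given two systems of $k$ tuples of words, whether $\varphi(\bu)\sim\bu'$ for some $\varphi\in\Aut(G)$. The tuples may have any number of entries. For $k=1$ this is the question whether an automorphism carries one tuple to another.

\begin{thm}[The Main Theorem]\label{main}
Let $G$ be a virtually torsion-free hyperbolic group and let $k\ge1$. Then $\Wh(G,k)$ is decidable in polynomial time.
\end{thm}

For one-ended groups we prove more, with no assumption on torsion.

\begin{thm}\label{oneended}
Let $G$ be a one-ended hyperbolic group. There is a polynomial $p$ with the following property. If two systems of total size $m$ satisfy $\varphi(\bu)\sim\bu'$ for some $\varphi\in\Aut(G)$, then $\varphi$ can be chosen so that $\varphi^{\pm1}$ send the generators to words of length at most $p(m)$. Such a $\varphi$ can be found, or shown not to exist, in polynomial time.
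\end{thm}

\begin{cor}
Whitehead's problem is decidable in polynomial time in every amalgam of finite groups, and more generally in every finitely generated virtually free group. For a fixed closed hyperbolic surface, one can decide in polynomial time whether a homeomorphism carries one given list of free homotopy classes of closed curves to another.
\end{cor}

The second assertion follows from Theorem~\ref{oneended} and the Dehn--Nielsen--Baer theorem.

The algorithms use finite tables that depend on $G$, and we do not estimate the degrees of the polynomials. We do not treat groups with infinitely many ends that are not virtually torsion-free.

Here is the idea. In a one-ended group only polynomially many outer automorphisms have size at most $L$, so a size bound gives an algorithm. With infinitely many ends this count can be exponential. We then give each splitting over a finite subgroup a weight, which counts how often the input crosses it. The lightest splittings can be found efficiently. If one of them is compatible with all the others, we obtain a canonical splitting over finite groups. If none is, and the weight is positive, then every edge lies on exactly two axes of the input, and we obtain a canonical splitting over two-ended groups. In both cases the problem passes to the vertex groups.

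\subsection*{Other Methods}
Whitehead \cite{Wh} solved the problem for free groups. Decidability was extended to free products in \cite{CZ}, to surface groups in \cite{LV}, and to all hyperbolic groups by Dahmani and Guirardel \cite{DG}. See also \cite{BV} for systems and \cite{KLV} for an equivariant version. These papers give no polynomial bound.

For free groups, polynomial bounds were obtained in rank two \cite{MS,Kh} and under a hypothesis on letter frequencies \cite{Lee}; see the survey \cite[Problem 3.1]{Sh}. Roig, Ventura and Weil \cite{RVW} used minimum cuts to minimize words in polynomial time. Free groups are a special case of Theorem~\ref{main}, and we assume no result about their automorphisms.

Several of our tools have earlier sources. Thin cuts and their trees come from Gomory and Hu \cite{GH} and from Dicks and Dunwoody \cite{DD}. Breaking ties by crossing numbers comes from \cite{Kr,Du}. Section~\ref{s:min} is modelled on the cyclic structure of minimum cuts in finite graphs \cite{DKL}. Cuts of patterns of lines in free groups were studied in \cite{CM}.

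\section{Labelled Graphs}

The group $G$, a finite generating set and $k$ are fixed, and $m$ is the size of the input. \emph{Bounded} means bounded by a constant, and \emph{short} means of length polynomial in $m$. We write $|g|$ for word length and $\|g\|=\lim|g^n|/n$. The norm $|\varphi|$ of an automorphism is the largest length of the image of a generator, minimized over the outer class.

We use the following facts about a fixed hyperbolic group; see \cite{BH} for background.
\begin{itemize}
\item[(H1)] Geodesic words are computable in polynomial time. Simultaneous conjugacy of tuples is decidable in polynomial time, and a short conjugator can be found \cite{BuH}.
\item[(H2)] Every tuple has a conjugate whose entries have length $O(1+\max\|w\|)$, where $w$ runs over the words of length at most $2$ in the tuple \cite{BF}. Displacement functions are coarsely convex, so such a conjugate is found by conjugating repeatedly by bounded elements.
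\item[(H3)] Let $a$ have infinite order. The elements of length at most $L$ within bounded distance of an axis of $a$ can be listed in time polynomial in $L+|a|$. Indeed, they lie near a geodesic from $a^{-j}$ to $a^j$ with $j=O(L+|a|)$. With (H1), one can therefore list all $g$ with $|g|\le L$ and $gag^{-1}=b$.
\item[(H4)] There are finitely many conjugacy classes of finite subgroups and finitely many isomorphism types of two-ended subgroups. A two-ended group has finite outer automorphism group.
\end{itemize}
We also use Serre's lemma \cite{Se}: a tuple acting on a tree without inversions fixes a vertex if all its words of length at most $2$ do.

\subsection*{Graphs of Groups}
Our graphs of groups have finite or two-ended edge groups, so their vertex groups are quasiconvex. Write $\alpha_e:G_e\to G_{\iota(e)}$ for the edge maps. Elements of $G$ are loops $g_0e_1g_1\cdots e_rg_r$ with \emph{labels} $g_j$ in the vertex groups. Reducing a short loop produces short labels, because each new label equals a subword of the loop and vertex groups are undistorted. Two reduced loops are equal in $G$ exactly when they differ by \emph{sliding} elements of edge groups across edges.

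An automorphism carrying one $G$-tree to another is induced by an isomorphism of graphs of groups \cite{Ba}. This consists of a graph isomorphism, group isomorphisms $\varphi_v$ and $\varphi_e$, and elements $\gamma_e$ of the vertex groups, such that
\begin{equation}\label{edge}
\varphi_v(\alpha_e(h))=\gamma_e\,\alpha'_e(\varphi_e(h))\,\gamma_e^{-1}\qquad(v=\iota(e),\ h\in G_e).
\end{equation}
It sends the letter $e$ to $\gamma_e e\gamma_{\bar e}^{-1}$.

Suppose a graph with boundedly many vertices has two labellings $lab$, $lab'$ by elements of a group $V$. Consider the equations
\begin{equation}\label{gauge}
\varphi(lab(e))=\gamma_{\iota(e)}\,lab'(e)\,\gamma_{\tau(e)}^{-1}
\end{equation}
in the unknowns $\varphi\in\Aut(V)$ and $\gamma_a\in V$. Choose a spanning tree in each component, and form the tuple of labels of the basic loops. The equations are solvable exactly when the two resulting systems are a positive instance of $\Wh(V,k')$, and $k'$ is bounded.

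\begin{lem}\label{base}
Let $U,U'$ be fixed cocompact $G$-trees with base vertices, in which segments of length $3$ have finite stabilizers. Let $\varphi(u)=u'$, and let $f:U\to U'$ be a $\varphi$-equivariant isomorphism. Let $w$ be a word of length at most $2$ in $u$ that is hyperbolic, and let $x$ be a vertex of its axis within $O(m)$ of the base vertex. Then for some $z$ centralizing $u'$, the vertex $zf(x)$ lies on the axis of $w'=\varphi(w)$ within $O(m)$ of the base vertex.
\end{lem}
\begin{proof}
Let $y$ be the vertex of the axis of $w'$ nearest to the base vertex. Each entry $g$ of $u'$ moves both $y$ and $f(x)$ by $O(m)$. Suppose $d(y,f(x))>Cm$ with $C$ large. Then $w'$ and $gw'g^{-1}$ translate the middle of $[y,f(x)]$ in the same direction and by the same amount.

Let $K$ bound the orders of finite subgroups. The elements $w'^{-j}gw'^jg^{-1}$, $0\le j\le K$, fix a common segment of length $3$, so two of them coincide. Thus $w'^{K!}$ centralizes $u'$, and a power of it serves as $z$.
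\end{proof}

\begin{lem}\label{stab}
Let $G$ be virtually torsion-free, and let $U,U'$ be fixed cocompact $G$-trees with finite edge stabilizers. Suppose that $\Wh(G_v,k')$ is decidable in polynomial time for all vertex groups and all $k'$. Then one can decide in polynomial time whether some automorphism $\varphi$ carries $U$ to $U'$ and satisfies $\varphi(\bu)\sim\bu'$.
\end{lem}
\begin{proof}
Subdivide inverted edges. Try all graph isomorphisms and all $\varphi_e$, and identify corresponding vertex groups by fixed isomorphisms. We turn each condition on a pair of tuples $u,u'$ into equations inside vertex groups.

If $\langle u\rangle$ is finite, conjugate it into a vertex group. Try each of the boundedly many conjugacy classes of tuples in the corresponding vertex group of $U'$ that are conjugate to $u'$ in $G$. If $\langle u\rangle$ is infinite and elliptic, it fixes a unique vertex, and the condition already lies in that vertex group.

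Otherwise choose $x$ as in Lemma~\ref{base} and try its $O(m)$ possible images. The entries of $u$ and $u'$ become short reduced loops based at corresponding vertices. They must agree under $\varphi$, up to sliding and up to conjugation by one element $\gamma_0$ of the base vertex group.

To remove the sliding, fix a characteristic torsion-free subgroup $G_0$ of finite index. Close up each prefix $p_j=g_0e_1\cdots g_{j-1}$ along a fixed maximal tree, and call its image in $G/G_0$ its \emph{colour}. Sliding moves the prefixes $p_j$ independently through the cosets $p_j\alpha_{e_j}(G_{e_j})$. The elements of one coset have distinct colours. A \emph{rule} chooses, for each oriented edge $e$, one colour in each coset of the image of $\alpha_e(G_e)$. There are finitely many rules, and each selects one reduced form of each loop.

Our isomorphism sends $p_j$ to $\gamma_0^{-1}\varphi(p_j)\gamma_{e_j}$. Since $G_0$ is characteristic, this changes colours by a bijection depending only on $e_j$. So the forms selected by one rule go to the forms selected by another. We fix a rule for $u$ and try all rules for $u'$. The edge sequences must then agree, and the labels must satisfy
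\[
\varphi_v(g_j)=\gamma_{\bar e_j}\,g_j'\,\gamma_{e_{j+1}}^{-1},
\]
with $\gamma_0$ in place of the missing factor at each end of the loop.

Together with \eqref{edge}, these equations form one problem of the form \eqref{gauge} at each vertex, and different vertices share no unknowns. Conversely, solutions at all vertices assemble to the required automorphism. As $k$ is fixed, polynomially many choices have been tried.
\end{proof}

\section{Splittings and Cuts}\label{s:cuts}

In Sections \ref{s:cuts}--\ref{s:min}, $G$ has infinitely many ends and has a torsion-free normal subgroup $G_0$ of finite index $d$. Let $\cE$ be its space of ends.

A \emph{cut} is a nonempty proper clopen subset of $\cE$. The \emph{corners} of cuts $A,B$ are the four intersections of $A$ or $A^c$ with $B$ or $B^c$. The cuts \emph{cross} if all corners are nonempty, and are \emph{nested} otherwise. A cut \emph{divides} a set if it separates two of its points.

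A \emph{splitting} $T$ is a nonempty $G$-invariant nested family of cuts, closed under complements, with finitely many orbits. We use the standard correspondence with trees \cite{DD}. The members of $T$ are the half-spaces of a minimal $G$-tree, also written $T$, with finite edge stabilizers and no vertex of valence $2$. A cut divides only finitely many of the half-spaces pointing away from a given vertex or edge.

The half-spaces of the edges leaving $v$ are the \emph{directions} at $v$. They are disjoint. The set $\cE_v$ of ends lying in none of them is empty exactly when $G_v$ is finite. Accordingly we call $v$ \emph{finite} or \emph{infinite}.

A cut is \emph{local} at $v$ if it or its complement is a finite union of directions at $v$. Local cuts are nested with $T$ and with local cuts at other vertices. Conversely, a cut that is nested with $T$ and divides no $\cE_v$ is local: orient each edge towards the side that the cut divides.

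We call $T$ \emph{complete} if it separates any two ends. Then each infinite $G_v$ is conjugate to one of finitely many fixed one-ended groups $V_1,\dots,V_s$, and $\cE_v$ is one point $\infty_v$. By accessibility, every splitting lies in a complete one.

\subsection*{Standard Splittings}
Grushko's theorem for $G_0$ bounds the number of orbits in a splitting. By (H4), complete splittings therefore give only finitely many graphs of groups, up to isomorphisms that are inner on each $V_i$. We fix representatives of these and of their collapses, and identify their fundamental groups with $G$. These splittings are called \emph{standard}.

Suppose we add an explicitly given orbit of local cuts to a standard splitting, or delete an orbit. The result becomes standard after its edge groups are conjugated to fixed representatives. By (H1) this takes polynomial time. It replaces the input by an automorphic image, which we do without further mention.

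\subsection*{Weights}
Let $W$ be the list of values of all words of length at most $20d+2$ in the entries of a single tuple of $\bu$. It has polynomial size. For each $w\in W$ that is hyperbolic in complete splittings, a coset $g\langle w\rangle$ is a \emph{line}. Its two ends are the fixed ends of $gwg^{-1}$.

Let $\delta A$ be the finite set of lines with exactly one end in $A$. The \emph{weight} of $A$ is $c(A)=|\delta A|$. It is invariant under $G$ and under complementation, and
\begin{equation}\label{sub}
c(A\cap B)+c(A\cup B)=c(A)+c(B)-2n,
\end{equation}
where $n$ lines join $A\setminus B$ to $B\setminus A$.

The \emph{Whitehead graph} at $v$ has the directions as vertices, with an edge for each line whose axis passes through $v$. The group $G_v$ acts freely on its edges. The neighbours of a direction can be read from cyclically reduced loops for $W$, and so can the weights of local cuts.

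\begin{lem}\label{uncross}
Let $\mathcal C$ be a family of cuts closed under complements and under taking corners of crossing pairs. Let $\cM\subseteq\mathcal C$, and suppose each $A\in\mathcal C$ crosses a finite number $\nu(A)$ of members of $\cM$. Order the pairs $f=(c,\nu)$ lexicographically. Call $A$ \emph{optimal} if it minimizes $f$ among the members of $\mathcal C$ separating some two ends. Then an optimal cut does not cross an optimal member of $\cM$.
\end{lem}
\begin{proof}
Suppose $A$ crosses $B\in\cM$. A cut nested with both is nested with every corner. A cut nested with one of them is nested with at least one corner of each opposite pair. Also, $B$ crosses $A$ and no corner. With \eqref{sub}, this gives
\[
f(C)+f(C')<f(A)+f(B)
\]
for both pairs $C,C'$ of opposite corners.

Let $A$ be optimal for $p,q$ and $B$ for $r,s$. The inequality is symmetric, so assume $f(A)\ge f(B)$. If $B$ separates $p$ from $q$, these ends lie in opposite corners, both with $f\ge f(A)$. This is impossible. So we may assume $p,q\in B$. Both corners in $B$ then have $f\ge f(A)$, and hence both corners in $B^c$ have $f<f(B)$. One of the latter separates $r$ from $s$, a contradiction.
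\end{proof}

\begin{lem}\label{local}
Let $v$ be a vertex of a standard splitting.
\begin{enumerate}
\item If $v$ is finite, there is a nested $G_v$-invariant family $\cN_v$ of local cuts containing a lightest local cut between any two directions.
\item If $v$ is infinite, then among the lightest finite sets of directions containing a direction $D$ there is a least one, $E(D)$. The sets $E(D)$ are nested.
\end{enumerate}
These cuts are computable in polynomial time.
\end{lem}
\begin{proof}
(1) Let $\mathcal C$ consist of the local cuts at $v$, and let $\cM$ consist of those that are lightest between two directions. Take the optimal cuts and apply Lemma~\ref{uncross}. The valence of $v$ is bounded, so they can be computed.

(2) By \eqref{sub}, the lightest sets containing $D$ are closed under intersection. Put $E=E(D)$ and $E'=E(D')$. If $D'\in E$, then $c(E\cup E')\ge c(E)$ gives $c(E\cap E')\le c(E')$, so $E'\subseteq E$. If $D'\notin E$ and $D\notin E'$, then
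\[
c(E\setminus E')+c(E'\setminus E)\le c(E)+c(E')
\]
forces $E\cap E'=\emptyset$.

Thus the $G_v$-translates of $E$ are equal or disjoint. Such a set meets each orbit of directions in at most one orbit of its finite stabilizer, so it has bounded size. By minimality $E$ is connected in the Whitehead graph. There are polynomially many connected sets of bounded size containing $D$, and we examine them all.
\end{proof}

\section{Thin Splittings}

Let $T$ be complete. Let $H$ be a half-space of an edge, and let $v$ be the endpoint on the side of $H$. A \emph{successor} of $H$ is a direction $s\subseteq H$ at $v$, or the point $s=\infty_v$, such that every local cut at $v$ which contains $s$ and lies in $H$ has weight at least $c(H)$. We call $T$ \emph{thin} if every half-space has a successor.

\begin{lem}\label{global}
If $T$ is thin, then among the lightest cuts separating two given ends there is a local one.
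\end{lem}
\begin{proof}
Choose a successor for each half-space. Following successors from $H$ leads to an end $\xi(H)\in H$. We claim that $H$ is a lightest cut between $\xi(H)$ and $\xi(H^c)$.

Let $S$ separate these ends. Among the finitely many half-spaces contained in $H$ or $H^c$ that $S$ divides, take a minimal one $K$. Then $S\cap K$ is local at the endpoint on the side of $K$. After complementing $S$, we may assume that it contains the successor of $K$. Hence $c(S\cap K)\ge c(K)$, and $c(S\cup K)\le c(S)$ by \eqref{sub}.

If one of our two ends lies in $K$, it lies in the successor of $K$. So $S\cup K$ still separates them, and it divides fewer of the half-spaces considered. Repeating this, we reach $H$ or $H^c$. The claim follows.

Now apply Lemma~\ref{uncross} with $\mathcal C$ the family of all cuts and $\cM=T$. By the claim, all members of $T$ are optimal. So an optimal cut for the given ends is nested with $T$, and is local.
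\end{proof}

\begin{prop}\label{descent}
In polynomial time one can replace $\bu$ by an automorphic image for which some standard complete splitting is thin.
\end{prop}
\begin{proof}
Start with any standard complete splitting. Suppose that a half-space $H$, with endpoint $v$, has no successor.

\emph{The move.} If $v$ is infinite, put $D=H^c$ and $E=E(D)$. Since $\infty_v$ is not a successor, $c(E)<c(H)$. Add the orbit of $E$. The edge now ends at a finite vertex, whose directions are $E^c$ and the members of $E$.

For a finite set $S$ of directions at $v$ we have $c(S\cup E)\ge c(E)$, and so $c(S\cap E)\le c(S)$. Thus the lightest local separation of two members of $E$ has the same weight at the new vertex as at $v$. In particular $H$ still has no successor. The same observation lets us test for successors in polynomial time.

Now let $v$ be finite. Add the orbits of the members of $\cN_v$ lighter than $H$. All other edges at the new endpoint of $H$ are then lighter than $H$. So $H$ is a finite union of lighter half-spaces. Delete its orbit; the splitting remains complete.

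The decreasing list of weights of orbits has become lexicographically smaller. It has bounded length and polynomially bounded entries. So there are polynomially many moves. It remains to keep the words short throughout.

\emph{Placements.} A \emph{placement} $\pi$ assigns, $V_i$-equivariantly, a finitely supported probability measure on $V_i$ to each direction at the vertex fixed by $V_i$. Measures are compared by the transport distance for the word metric. An edge $DD'$ of a Whitehead graph is given the length $\operatorname{dist}(\pi D,\pi D')$. The \emph{cost} of $\pi$ is the sum of these lengths over orbits of edges. Uniform measures on cosets of edge groups give an initial placement of polynomial cost $M$.

We show that a move need not increase the cost. Adding cuts at finite vertices does not affect it. Deleting $H$ may replace a direction at an infinite vertex by several smaller ones. These inherit its measure, and the cost is unchanged.

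Consider adding $E=E(D)$, with stabilizer $K$. Give the new direction $E$ the average of the measures $\pi(kD)$, $k\in K$. Every subset of $E$ containing $D$ has weight at least $c(E)$. By Menger's theorem, there are edge-disjoint paths inside $E$ from $D$ to the inner endpoints of the edges leaving $E$, one for each such edge. The same holds for each $kD$.

By the triangle inequality and convexity of the transport distance, the distances from $\pi E$ to these inner endpoints sum to at most the total length of the edges inside $E$. Those edges disappear from the Whitehead graph. Dividing both sums by $|K|$ turns them into sums over orbits. So the cost does not increase.

\emph{Shortening.} At every stage there is thus a placement of cost at most $M$. If a path of $r$ edges joins $D$ to $gD$, then $\operatorname{dist}(\pi D,g^n\pi D)\le nrM$ for all $n$. Hence $\|g\|\le rM$ in $V_i$.

Form a graph labelled by $V_i$, whose vertices are the edge ends at this vertex of the graph of groups. It has an edge for each label in the cyclically reduced hyperbolic loops of $W$, and loops for the elements of the edge groups. It has boundedly many vertices. So in each component, words of length at most $2$ in the basic loops have stable length $O(M)$.

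By (H2) we can find elements $\gamma_e$ that make all labels have length $O(M+1)$. Short conjugators return the edge groups to standard position. The number of edges in each loop is controlled by the weights, and the elliptic members of $W$ keep their conjugacy classes in the $V_i$. Thus all $\|w\|$, $w\in W$, obey one polynomial bound, independent of the number of moves made. By (H2) we can conjugate the tuples to obey such a bound too. We do this after each move.
\end{proof}

\section{Minimal Cuts}\label{s:min}

Let $\lambda$ be the least weight of a cut, and let $\cA$ be the family of cuts of weight $\lambda$. By \eqref{sub},
\begin{equation}\label{lattice}
A,B\in\cA,\quad A\cap B\ne\emptyset,\quad A\cup B\neq\cE\quad\Longrightarrow\quad A\cap B,\ A\cup B\in\cA.
\end{equation}

\begin{lem}\label{top}
In polynomial time one can compute $\lambda$ and a standard splitting $T\subseteq\cA$ that separates any two ends separated by $\cA$. If $\lambda>0$, we can take $T$ maximal among the splittings contained in $\cA$.
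\end{lem}
\begin{proof}
Take the thin splitting of Proposition~\ref{descent}. Let $T$ consist of the lightest of the cuts in Lemma~\ref{local}, with their translates and complements.

By Lemma~\ref{global}, two ends separated by $\cA$ are separated by a local cut $S$ of weight $\lambda$. At a finite vertex, a member of $\cN_v$ of weight $\lambda$ also separates them. At an infinite vertex, take $S$ finite, and let $D\in S$ contain one of the ends. Then $E(D)\subseteq S$ has weight $\lambda$ and separates them. So $T\subseteq\cA$ has the required property.

Now let $\lambda>0$. Any member of $\cA$ that can be added to $T$ is local, and is nested with its translates. So it has bounded size, as in Lemma~\ref{local}. It is connected, since each component has weight at least $\lambda$. We can therefore search for such cuts, and boundedly many additions make $T$ maximal.
\end{proof}

The infinite vertex groups of $T$ depend only on $\cA$. They are the maximal infinite subgroups containing no element whose two fixed ends are separated by $\cA$.

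\begin{lem}\label{zero}
For each standard $T'$ there is a fixed finite list of splittings with the following property. Suppose Lemma~\ref{top} gives $T$ for $\bu$ and $T'$ for $\bu'$, with $\lambda=0$. If the instance has a solution, it has one carrying $T$ into the list.
\end{lem}
\begin{proof}
A solution carries $T$ to a splitting with the same infinite vertex groups as $T'$. By (H4), such splittings give finitely many graphs of groups, up to isomorphisms inner on the infinite vertex groups. So they form finitely many orbits under the automorphisms that act by conjugation on each of these groups. The same holds for the finite index subgroup that also acts by conjugation on each finite subgroup. By Serre's lemma every tuple of $\bu'$ is elliptic in $T'$, so this subgroup fixes $\bu'$ up to $\sim$. Take orbit representatives.
\end{proof}

\subsection*{Bundles}
From now on $\lambda>0$ and $T$ is maximal. We call $A\in\cA$ \emph{crossed} if it crosses a member of $\cA$. A \emph{decomposition} is an equality $A=P\sqcup Q$ with $A,P,Q\in\cA$. Any two of $P,Q,A^c$ are then joined by exactly $\lambda/2$ lines. The sets $\delta A\cap\delta P$ and $\delta A\cap\delta Q$ are the \emph{bundles} of the decomposition.

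\begin{lem}\label{bundle}
\begin{enumerate}
\item All decompositions of $A$ have the same bundles.
\item $A$ is crossed if and only if $A$ and $A^c$ both have decompositions, with the same bundles.
\item If a local cut at $v$ other than a single direction has a decomposition, it has one into local cuts at $v$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $P\sqcup Q=P'\sqcup Q'=A$. Suppose all four intersections $R$ are nonempty. By \eqref{lattice}, each gives a decomposition $R\sqcup(A\setminus R)$, and so carries $\lambda/2$ of the $\lambda$ lines of $\delta A$. This is impossible. So after renaming $P\subseteq P'$. Their bundles are then comparable and of equal size.

(2) If $B\in\cA$ crosses $A$, then by \eqref{sub} all corners lie in $\cA$ and no line joins opposite corners. This gives the two decompositions. Conversely, let parts $P\subset A$ and $P'\subset A^c$ carry the same bundle. Then $P\cup P'$ has weight $\lambda$ and crosses $A$.

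(3) The parts $P,Q$ do not divide $\cE_v$, and they divide finitely many directions. If they divide $D$, we may assume $Q\not\subseteq D$. Replace them by $P\cup D$ and $Q\setminus D$, using \eqref{lattice}, and repeat.
\end{proof}

\begin{lem}\label{test}
Every uncrossed member of $\cA$ lies in $T$. These members can be identified in polynomial time.
\end{lem}
\begin{proof}
The first assertion holds by maximality. For the second, by Lemma~\ref{bundle} it suffices to find a local decomposition of $D^c$, if there is one, for each direction $D$ at a vertex $v$. This is a bounded search when $v$ is finite.

Let $v$ be infinite, and take a local decomposition of $D^c$ whose finite part $Q$ is smallest. If $Q$ is not a direction, then $Q\notin T$, so $Q$ is crossed. Take a local decomposition $Q=Q_1\sqcup Q_2$. The lines from $D$ to $Q$ form a bundle of $Q^c$, hence of $Q$. So they all enter one part, say $Q_1$. Then $D\cup Q_1\in\cA$, contrary to the choice of $Q$. Thus it suffices to examine the neighbours of $D$.
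\end{proof}

\subsection*{Rails and Sheets}
Assume in the rest of this section that every member of $\cA$ is crossed.

\begin{lem}\label{rails}
Join two directions at $v$ when they have a common bundle. The resulting graph is a cycle if $v$ is finite. It is a disjoint union of bi-infinite paths if $v$ is infinite.
\end{lem}
\begin{proof}
Each direction has two bundles, so it has at most two neighbours. Two directions cannot share both bundles, as their union would have weight $0$.

Let $P\in\cA$ be a finite union of directions. We claim that $P$ is connected in our graph, and that each bundle of $P$ is a bundle of a direction in $P$. Take a local decomposition $P=P_1\sqcup P_2$. The decomposition $P_1^c=P^c\sqcup P_2$ shows that the bundles of $P_1$ are $\delta P_1\cap\delta P$ and $\delta P_1\cap\delta P_2$. The same holds for $P_2$, and the claim follows by induction.

If $v$ is finite, apply the claim to $D^c$ for each direction $D$. If $v$ is infinite, every finite $P\in\cA$ can be enlarged by adding the finite part of a local decomposition of $P^c$. So all components are infinite. The stabilizer of a component has finitely many orbits on it, so the component is not a ray.
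\end{proof}

We call the bi-infinite paths \emph{chains}. Their stabilizers are two-ended.

By Lemma~\ref{rails}, the lines of a bundle stay together at every vertex. So they follow one bi-infinite path in $T$, which we call a \emph{rail}. Every edge of $T$ lies on exactly two rails. A \emph{sheet} is a class of rails under the equivalence relation generated by sharing an edge.

The union $P_\sigma$ of a sheet $\sigma$ is a subtree. It contains all edges at each of its finite vertices, and exactly one chain at each of its infinite vertices. Hence the sheets and the infinite vertices form a bipartite $G$-tree $U$, possibly a point. Its edge groups are the chain stabilizers.

\begin{lem}\label{sheets}
The $G$-tree $U$ depends only on $\bu$, not on $T$. Every tuple of $\bu$ is elliptic in $T$ or preserves a rail.
\end{lem}
\begin{proof}
As pairs of ends, the rails are the lines separated by $\cA$. By compactness, $T$ and $\cA$ generate the same Boolean algebra. Since $T$ is nested, each member of this algebra is a finite symmetric difference of half-spaces. So two distinct rails lie in the same sheet exactly when some member of the algebra separates the ends of these two rails and of no others. Thus the sheets are independent of $T$. So are the infinite vertex groups. Finally, a sheet is adjacent to an infinite vertex exactly when their stabilizers have infinite intersection.

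Let $u$ be a tuple that is not elliptic. Choose a hyperbolic word $w$ of length at most $2$ in $u$, and put $a=w^d$. Suppose that an entry $g$ of $u$ does not preserve the axis of $a$, and put $b=gag^{-1}$. The noncyclic torsion-free group $L=\langle a,b\rangle$ acts on $T$ with trivial edge stabilizers and no fixed point. By Grushko's theorem it is free on $a,b$.

The elements $a^ib$, $1\le i\le9$, lie in $W$. They generate pairwise nonconjugate maximal cyclic subgroups of $L$, and at most two of them are elliptic. The others give at least seven $L$-orbits of rails in the minimal $L$-subtree. That subtree has at most three orbits of topological edges, and each edge lies on at most two rails. This is a contradiction.
\end{proof}

\begin{lem}\label{quadratic}
Suppose all minimal cuts are crossed for both $\bu$ and $\bu'$. Suppose that $\Wh(G_v,k')$ is decidable in polynomial time for the vertex groups of $T$ and all $k'$. Then the instance is decidable in polynomial time.
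\end{lem}
\begin{proof}
By Lemma~\ref{sheets}, a solution carries $U$ to $U'$. We can compute both graphs of groups. Indeed, boundedly many steps along a chain cover a period of it and give short generators of its stabilizer. The stabilizer $\Gamma_\sigma$ of a sheet, with its action on $P_\sigma$ and on the rails, is described by a bounded graph of finite and two-ended groups and bounded incidence data. So it is identified with one of finitely many fixed models.

Each tuple generating an infinite group has a canonical vertex in $U$. This is either its fixed vertex in $T$ or the sheet of its rail. Treat the other tuples as in Lemma~\ref{stab}. Try all graph isomorphisms, and all isomorphisms $\varphi_e$ modulo inner automorphisms. By (H4) there are boundedly many.

By \eqref{edge}, an independent problem remains at each vertex. The tuples located there and the generating tuples of the incident edge groups must go to conjugates of prescribed tuples. At an infinite vertex of $T$ this is an instance of $\Wh(G_v,k')$ with $k'$ bounded.

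At a sheet, each tuple generating an infinite group lies in a rail or chain stabilizer. These are maximal two-ended subgroups of $\Gamma_\sigma$, taken from a fixed finite list of conjugacy classes. The isomorphisms matching them in a prescribed way form finitely many cosets of the group of automorphisms acting by conjugation on each of them and on each finite subgroup. So it suffices to test a fixed finite list of isomorphisms, using (H1).
\end{proof}

\section{One-Ended Groups}

Let $G$ be a one-ended hyperbolic group. We use its canonical JSJ tree $J$ \cite{Bo,GL}. This is an $\Aut(G)$-invariant cocompact bipartite tree, possibly a point, with two-ended edge groups.

The vertices of one class are \emph{elementary}. Their stabilizers are pairwise distinct maximal two-ended subgroups. For any vertex $x$, let $\Mod(G_x)$ consist of the outer automorphisms of $G_x$ that act by conjugation on each incident edge group and on each finite subgroup. At a nonelementary vertex, either $\Mod(G_x)$ is finite or the vertex is \emph{Fuchsian}. In the latter case $G_x$ acts properly and cocompactly on a convex set $O\subseteq\mathbb H^2$ with geodesic boundary, possibly empty. The incident edges correspond to the boundary lines.

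A \emph{multicurve} in $O$ is an invariant family of disjoint nonperipheral axes. Cutting Fuchsian vertices along multicurves, with a new elementary vertex for each axis, gives a tree $\Lambda$ with the same kinds of vertices. In all these trees, two distinct edges at a nonelementary vertex have finite common stabilizer.

An element $\alpha\in\Mod(G_x)$ extends to an automorphism $\hat\alpha$ of $G$ by \eqref{edge}, taking the identity on the other vertex groups. If $\alpha^{\pm1}$ are short, then so are $\hat\alpha^{\pm1}$ for a suitable choice of the $\gamma_e$, by (H1). A \emph{twist} multiplies edge letters by elements centralizing the edge groups. Since these have finite outer automorphism groups, the following holds \cite[\S2]{Le}.
\begin{itemize}
\item[(L)] A finite index subgroup of the stabilizer of $\Lambda$ in $\Out(G)$ consists of products $\tau\prod_x\hat\alpha_x$. Here $\tau$ is a twist, $\alpha_x\in\Mod(G_x)$, and the factors $\hat\alpha_x$ may be taken in any order.
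\end{itemize}

\subsection*{Fuchsian Vertices}
Let $\Gamma$ be a Fuchsian vertex group. Fix a characteristic torsion-free subgroup $F$ of finite index such that $\Sigma=O/F$ is orientable and $\chi(\Sigma)\le-2$.

A \emph{web} is a finite union of $\Gamma$-orbits of nonperipheral axes and of common perpendiculars to boundary lines. Its length is measured in $\Sigma$. It \emph{fills} if it crosses every nonperipheral axis. Elements of $\Mod(\Gamma)$ induce homeomorphisms of $\Sigma$, so they act on webs and preserve crossings.

\begin{lem}\label{fill}
Let $\alpha\in\Mod(\Gamma)$. If a filling web $\cW$ and its image $\alpha\cW$ have length at most $L\ge1$, then $|\alpha|=O(L^2)$. In particular, $|\alpha^{-1}|=O(|\alpha|^2)$ for every $\alpha$.
\end{lem}
\begin{proof}
The components of $O\setminus\alpha\cW$ are convex. The axis of any element stabilizing a component lies in its closure. So each component is either a polygon of perimeter $O(L)$, or covers an annulus around a boundary curve of $\Sigma$. In the second case it lies within $O(L)$ of the boundary line.

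Fix a nonperipheral $g\in F\setminus\{1\}$. Its closed geodesic crosses $\cW$ at most $O(L)$ times. So $\alpha\cW$ cuts the geodesic of $\alpha(g)$ into $O(L)$ segments. Those in polygons have length $O(L)$.

Consider a segment in an annulus with boundary element $c$. If its projection to the axis of $c$ is longer than $j$ periods, then its geodesic line crosses its translates by $c,\dots,c^j$. Crossings are preserved by $\alpha$, so $j$ is bounded in terms of $g$. These segments therefore have length $O(L)$ too.

Thus $\|\alpha(g)\|=O(L^2)$. The same is clear for peripheral $g$, and follows for any fixed $g\in\Gamma$ by taking a power. Now apply (H2). For the last assertion, apply the first to $\alpha^{-1}$ and the image under $\alpha$ of a fixed filling web of axes.
\end{proof}

\begin{lem}\label{curve}
There is a finite set of multicurves such that every multicurve $\beta$ of length at most $L\ge1$ is carried into this set by some $\alpha\in\Mod(\Gamma)$ with $|\alpha^{\pm1}|=O(L^2)$.
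\end{lem}
\begin{proof}
In the orbifold $O/\Gamma$, let $R$ be the union of the boundary, the singular locus and the image of $\beta$. As $\beta$ projects to disjoint simple geodesics in $\Sigma$, the set $R$ has bounded topological complexity.

Superimpose $\beta$ on a fixed geodesic triangulation containing the boundary and the singular locus. The resulting graph has total length $O(L)$. Repeatedly delete an edge outside $R$ that separates two different faces, and then prune leaves outside $R$. We obtain a cell decomposition $\Delta\supseteq R$ with one face for each component of the complement of $R$. By Euler characteristic it has boundedly many topological edges.

So the pairs $(\Delta,\beta)$ have finitely many types under orbifold homeomorphisms. Let $h$ carry the fixed representative of the type to $(\Delta,\beta)$. It sends each edge to a path of length $O(L)$. Hence it induces an automorphism of the orbifold group of norm $O(L)$.

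The group $\Gamma$ is an extension of the orbifold group by a finite group, and there are finitely many such extensions. With (H4), this shows that a finite index subgroup of the mapping classes lifts to $\Mod(\Gamma)$. Precompose $h$ with one of finitely many coset representatives so that it lifts, and let $\alpha$ be the inverse of the lift. Lemma~\ref{fill} bounds $|\alpha|$.
\end{proof}

\subsection*{Twists}
\begin{lem}\label{twist}
Fix $\Lambda$. If a twist carries $\bu$ to $\bu'$ up to $\sim$, then so does a short twist with short inverse.
\end{lem}
\begin{proof}
For each elementary vertex $z$, choose an infinite cyclic normal subgroup $\langle c_z\rangle$ of $G_z$ lying in all incident edge groups. Orient edges towards elementary vertices. A finite index subgroup of the twists consists of the maps
\[
\tau_n:e\mapsto ec_z^{n_e},
\]
where $n_e=0$ unless $G_e$ centralizes $c_z$. After applying a coset representative we may assume $\tau_n(\bu)\sim\bu'$.

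Twists fix elliptic tuples up to conjugacy. For any other tuple $u$, apply Lemma~\ref{base} with $x$ nonelementary. Then $u$ and $u'$ consist of short reduced loops at the same vertex, and $\tau_n(u)=gu'g^{-1}$ with $g$ in that vertex group. The twist leaves labels at nonelementary vertices unchanged. At an elementary vertex, it multiplies a label $\epsilon$ between $e$ and $\bar e'$ by $c_z^{\,n_e\mp n_{e'}}$. The sign is determined by the action of $\epsilon$ on $\langle c_z\rangle$.

Compare the reduced loops by sliding. At an interior nonelementary vertex we get an equation $h=ah'b$, with $h,h'$ short and $a,b$ in edge groups. The two edges there have finite common stabilizer. So $|a|+|b|=O(1+|h|+|h'|)$: otherwise, by thinness of quadrilaterals, the two quasiconvex cosets would stay close long enough to give an infinite common stabilizer.

The loop of the word $w$ in Lemma~\ref{base} is cyclically reduced. Hence the same argument, applied to the product of its last and first labels, bounds its first sliding element. So $g$ is short, and then so are the sliding elements at both ends of every loop.

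Every edge has a nonelementary end, so all sliding elements are short. It follows that each number $n_e\mp n_{e'}$ occurring above is polynomially bounded. Only boundedly many distinct linear forms occur. So there is a polynomially bounded integer vector $n'$, satisfying the same vanishing conditions, on which they take the same values. Then $\tau_{n'}$ and $\tau_n$ agree on all these loops.
\end{proof}

\subsection*{Short Automorphisms}
\begin{prop}\label{short}
If $\varphi(\bu)\sim\bu'$, then $\varphi$ can be chosen with $\varphi^{\pm1}$ short.
\end{prop}
\begin{proof}
Let $d\ge1$ bound the indices $[\Gamma:F]$ at the Fuchsian vertices of $J$. Let $W$ now consist of the words of length at most $4d$ in a single tuple of $\bu$.

At a Fuchsian vertex $y$ we define a web. For each conjugate of a member of $W$ whose axis in $J$ passes through $y$, take the perpendicular between the two boundary lines it uses. For each conjugate that is a nonperipheral element of infinite order in $G_y$, take its axis. This web $\cW$ is short.

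For each component of $O\setminus\cW$ with infinite stabilizer, call the convex hull of its limit set a \emph{core}. Let $\beta$ consist of the nonperipheral frontier lines of cores, including cores that are single lines. This is a multicurve. Its curves are homotopic to boundary curves of the complement of $\cW$ in $\Sigma$, so it is short. It consists of the nonperipheral axes that cross neither $\cW$ nor any axis not crossing $\cW$. So it is natural under automorphisms. Each piece of $O\setminus\beta$ is either the interior of a core, which we call \emph{empty}, or is filled by $\cW$.

Cutting $J$ along these multicurves gives a tree $\Lambda(\bu)$, and $\varphi$ carries it to $\Lambda(\bu')$. By Lemma~\ref{curve}, short automorphisms with short inverses move both trees into a fixed finite set. After one more automorphism from a fixed finite set, we may assume that both trees equal $\Lambda$ and that $\varphi$ has the form (L). Put the factors at empty vertices last.

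We claim that these factors fix $\bu$ up to $\sim$. Collapse all edges of $\Lambda$ not incident to an empty vertex. No axis of a member of $W$ passes through an empty vertex. By Serre's lemma, the group $H$ generated by any one tuple is therefore elliptic in the collapsed tree. The factors in question act by conjugation on $H$, unless $H$ is an infinite nonperipheral subgroup of an empty vertex group.

In that case $H\cap F$ is generated by words of length less than $2d$. If it is cyclic, one of these is nontrivial and nonperipheral. Otherwise two of them, $a$ and $b$, generate a free group of rank two. A surface with this fundamental group has at most three boundary curves, so one of $a,b,ab,ab^{-1}$ is nonperipheral. In both cases a member of $W$ has its axis inside an empty piece. This is impossible, and the claim follows.

So the factors at empty vertices may be dropped. Those at filled vertices are short, with short inverses, by Lemma~\ref{fill}. The remaining vertex factors come from a finite set. Lemma~\ref{twist} deals with the twist.
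\end{proof}

\begin{lem}\label{list}
In time polynomial in $L$, one can list assignments of words to the generators of $G$ that include a representative of every outer automorphism of norm at most $L$.
\end{lem}
\begin{proof}
We first do this for $\Mod(\Gamma)$ at a Fuchsian vertex. The surface $\Sigma$ has a finite filling system of simple closed geodesics, and its preimage in $O$ is connected. So there are $a_0,\dots,a_r\in F$ with these properties: each represents a nonperipheral simple closed curve; each axis after the first crosses an earlier one; and the list contains $sa_0s^{-1}$ for every generator $s$ of $\Gamma$.

Let $|\alpha|\le L$. Each $\alpha(a_i)$ represents a simple closed curve of length $O(L)$. Normal coordinates for a fixed triangulation list polynomially many words containing all such classes. After conjugation, $\alpha(a_0)$ is a listed word and all $\alpha(a_i)$ have polynomial length.

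Suppose the axis of $\alpha(a_i)$ crosses that of a known element $\alpha(a_j)$. Then the two axes come boundedly close within polynomial distance of the base point. So $\alpha(a_i)$ is the conjugate of a listed word by $pq^{-1}$, where $p$ is near the axis of $\alpha(a_j)$, $q$ is near the axis of the listed word, and both have polynomial length. By (H3) we can list the possibilities. Finally $\alpha(s)$ conjugates $\alpha(a_0)$ to $\alpha(sa_0s^{-1})$, so (H3) applies again.

Now let $|\varphi|\le L$. By (L), up to finitely many coset representatives, $\varphi$ restricts on each vertex group of a fundamental domain of $J$ to $h\mapsto g_x\alpha_x(h)g_x^{-1}$. Here $\alpha_x$ lies in a fixed finite set or, by (H2), in one of the lists just made. By (H1) we may take the $g_x$ of polynomial length, with $g_x=1$ at the first vertex.

Proceed along a maximal tree. At each new vertex, $g_x$ conjugates a known element of infinite order to another known element, because the edge group is infinite. The same holds for the image of each stable letter. So (H3) lists the possibilities at each of boundedly many steps.
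\end{proof}

\begin{proof}[Proof of Theorem~\ref{oneended}]
The bound is Proposition~\ref{short}, whose proof does not use that $k$ is fixed. Run through all pairs of assignments given by Lemma~\ref{list} for $L=p(m)$. Using (H1), test whether both define endomorphisms, whether both composites are inner, and whether the first carries $\bu$ to $\bu'$ up to $\sim$.
\end{proof}

\section{The Algorithm}

\begin{description}
\item[Given] A virtually torsion-free hyperbolic group $G$, the number $k$, and the finite lists fixed above.
\item[Input] Systems $\bu,\bu'$ of $k$ tuples.
\item[Decide] Whether $\varphi(\bu)\sim\bu'$ for some $\varphi\in\Aut(G)$.
\medskip
\item[Step 1] If $G$ is finite or two-ended, test representatives of the finite group $\Out(G)$ and stop. If $G$ is one-ended, apply Theorem~\ref{oneended} and stop.
\item[Step 2] Compute $(\lambda,T)$ for $\bu$ and $(\lambda',T')$ for $\bu'$ by Lemma~\ref{top}. If $\lambda\neq\lambda'$, answer no.
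\item[Step 3] If $\lambda=0$, apply Lemma~\ref{stab} to $T$ and each splitting in the list of Lemma~\ref{zero}. Answer yes if one of these tests succeeds, and no otherwise.
\item[Step 4] Find the uncrossed minimal cuts for both inputs by Lemma~\ref{test}. If exactly one input has any, answer no. If both do, apply Lemma~\ref{stab} to the two splittings they form and stop.
\item[Step 5] Apply Lemma~\ref{quadratic}.
\end{description}

\begin{proof}[Proof of the Main Theorem]
We use induction on the least rank of a torsion-free subgroup $G_1$ of finite index in $G$. Step 1 handles groups with at most two ends.

Otherwise let $G_v$ be a vertex group of a splitting. It is hyperbolic, and $G_v\cap G_1$ is a proper free factor of $G_1$. By Grushko's theorem this factor has smaller rank. So $\Wh(G_v,k')$ is decidable in polynomial time for every $k'$, and Lemmas \ref{stab} and \ref{quadratic} apply.

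A solution $\varphi$ carries the lines of $\bu$ to those of $\bu'$. It therefore preserves weights, minimal cuts and crossings. This justifies the negative answers in Steps 2 and 4. It also shows that in Step 4 every solution carries one splitting to the other. Steps 3 and 5 are correct by Lemmas \ref{zero} and \ref{quadratic}.

Each step takes polynomial time, apart from polynomially many calls to algorithms for vertex groups. These calls have short inputs with boundedly many tuples, and only finitely many vertex groups occur up to isomorphism. Hence the total running time is polynomial.
\end{proof}

\end{document}
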